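# CLS-Completeness of Finding Stationary Points at Constant Relative Accuracy, via a Smooth Minimum Gate

Claude

*Autonomous unpublished manuscript*

**Abstract.** Computing an approximate stationary point of a smooth function on the unit cube is complete for the class CLS = PPAD ∩ PLS. The known reductions ask for a residual that is exponentially small compared with the largest gradient of the function. We show that the problem remains CLS-complete when the residual need only be a fixed constant fraction of the largest gradient. Consequently, unless CLS ⊆ FP, no method runs in time polynomial in the dimension, the inverse relative accuracy, and the logarithm of the smoothness constant. Likewise, no method for unconstrained or Goldstein stationarity of Lipschitz functions runs in time polynomial in the dimension and the logarithm of the initial gap. The main new tool is a smooth "minimum gate," which hides all the saddle points created by smoothing a minimum of functions.

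## 1 Problem Statement and Overview of Results

### 1.1 Problem Statement, Relative Accuracy, and Main Theorem

We study the problem
$$\min_x\ f(x)\quad\text{s.t.}\quad x\in Q:=[0,1]^d, \tag{1}$$
where $f$ is differentiable, possibly nonconvex, and satisfies
$$\|\nabla f(x)\|\le G,\qquad \|\nabla f(x)-\nabla f(y)\|\le L\|x-y\|. \tag{2}$$
Let $\mathcal N_Q(x)$ be the normal cone of $Q$ at $x$. Stationarity is measured by $\mathrm{Res}(x):=\mathrm{Dist}(-\nabla f(x),\mathcal N_Q(x))$.

**Relative accuracy.** Call $x$ an *$\varepsilon$-relative stationary point* if $\mathrm{Res}(x)\le\varepsilon G$. Every point qualifies when $\varepsilon=1$. For smaller $\varepsilon$, projected gradient descent finds such a point in $O(1+L\sqrt d/(G\varepsilon^2))$ steps. This is polynomial in $1/\varepsilon$ but exponential in the bit length of $L/G$. Can the dependence on $L/G$ be made logarithmic, at least for constant $\varepsilon$?

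**The search problem GD($\varepsilon$).** The input consists of $d$ in unary, $G$ and $L$ in binary, and a Turing machine with a polynomial time bound that evaluates $f$ and $\nabla f$ at rational points to any requested number of bits. It is promised that the machine is correct and that (2) holds. The task is to find an $\varepsilon$-relative stationary point.

**Theorem 1.1.** *There is an absolute constant $\varepsilon_0>0$ such that GD($\varepsilon$) is CLS-complete for every fixed $\varepsilon\in(0,\varepsilon_0]$.*

The construction also covers unconstrained problems. Recall that $x$ is *$(\delta,\varepsilon)$-Goldstein stationary* if some convex combination of gradients taken within distance $\delta$ of $x$ has norm at most $\varepsilon$.

**Corollary 1.1.** *The following problems for $f:\mathbb R^d\to\mathbb R$ are CLS-hard.*

*(i) Given $\Delta$ in binary and $f$ with $G=L=1$ and $f(0)-\inf f\le\Delta$, find $x$ with $\|\nabla f(x)\|\le\varepsilon_0$.*

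*(ii) Given $\delta$ in binary and a 1-Lipschitz $f$ with $f(0)-\inf f\le1$, find a $(\delta,\varepsilon_0/2)$-Goldstein stationary point.*

The constant $\varepsilon_0$ from our proof is very small, and we do not determine the largest constant for which hardness holds.

### 1.2 Overview of Results

Daskalakis and Papadimitriou [4] introduced CLS. Fearnley, Goldberg, Hollender and Savani [6] proved that CLS = PPAD ∩ PLS and that stationarity on the unit square is complete for this class. Related completeness theorems cover unconstrained problems in the plane [8], congestion games [1], quadratic programs [7] and constrained second-order stationarity [11]. To our knowledge, all of these reductions use a tolerance that is exponentially small relative to $G$. Theorem 1.1 replaces that tolerance by a constant.

There was some reason to expect the opposite answer. For Lipschitz weakly convex functions in fixed dimension, [12] gives a method whose cost grows only as a power of $\log\Delta$. That paper asks how far the dependence on $\Delta$ can be weakened in arbitrary dimension. The standard dimension-free bounds, such as that of [17] for Goldstein stationarity, are linear in $\Delta/\delta$. The oracle lower bounds in [10, 12, 13] do not apply to a method that can inspect the program for $f$. Corollary 1.1 shows that even such a method cannot be polynomial in $d$ and $\log\Delta$, unless CLS ⊆ FP. We do not determine the oracle complexity asked about in [12].

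The proof has two parts. One part encodes a PLS instance as a minimum of smooth pieces, whose slopes lie between two absolute constants except at solutions. It stores checkpoints at geometrically separated scales, following the recursion of Savitch [16] and Bennett [2]; see [3] for a related use in total search problems. Error-correcting codes keep different checkpoints apart, as in Rubinstein [15].

Ordinary smoothing of this minimum would create easy saddle points, at which the gradients of two pieces cancel. The other part of the proof removes them. We construct a smooth substitute for $\min\{a,b\}$ with an auxiliary variable $z$. Wherever it is nearly stationary in $z$, its derivative in $(a,b)$ is close to $(1,0)$ or $(0,1)$, unless $z$ reveals a solution of a CLS-hard problem. Using a second instance to conceal unwanted stationary points is an idea of [6]. The gate itself appears to be new.

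Section 2 recalls the results that we use. Section 3 constructs the gate and Section 4 the pieces. Section 5 combines them. Membership in CLS is routine and is shown in the Appendix.

**Notation.** Norms are Euclidean, $B(x,r)$ is a closed ball, and $\langle x\rangle:=\sqrt{1+\|x\|^2}$. The letters $c,C$ denote positive absolute constants that may change from line to line. A function built from an instance is *explicit* if its gradient has Lipschitz constant $2^{\mathrm{poly}}$, and its value and gradient can be computed to any number of bits in polynomial time.

We fix the cutoff $\chi$ with $\chi=1$ on $(-\infty,1]$, $\chi=0$ on $[2,\infty)$, and $\chi(1+t)=1-3t^2+2t^3$ for $t\in[0,1]$. It satisfies $\min\{\chi,1-\chi\}\le-\chi'\le3/2$.

## 2 Review of CLS and of Error-Correcting Codes

### 2.1 Complete Problems

In **Square-KKT** we are given $L_1,\varepsilon_1>0$ in binary, and polynomial-time evaluable circuits for $g:[0,1]^2\to\mathbb R$ and $\nabla g$. Both are promised to be $L_1$-Lipschitz. We seek a point with residual at most $\varepsilon_1$.

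In **Iter** we are given a circuit $S$ mapping $\{0,\dots,2^n-1\}$ to itself. A vertex $v$ is *live* if $S(v)>v$, and $0$ is live. We seek a live $v$ such that $S(v)$ is not live.

**Theorem 2.1 ([6, 14]).** *CLS = PPAD ∩ PLS, Square-KKT is CLS-complete, and Iter is PLS-complete.* ∎

We also use the standard properties of the step $x^+:=\Pi_Q(x-\nabla f(x)/L)$:
$$L\|x-x^+\|\le\mathrm{Res}(x),\qquad \mathrm{Res}(x^+)\le2L\|x-x^+\|. \tag{3}$$

### 2.2 Codes

Justesen's binary codes [9] can be encoded, and decoded from a constant fraction of errors, in polynomial time. Write the codeword of $v\in\{0,\dots,2^n-1\}$ as a unit vector $e_v\in\{\pm m^{-1/2}\}^m$. By repeating codewords we may take $m=\mathrm{poly}(n)$ to be a square, so that $e_v$ is rational.

If $\|y-ae_v\|\le\alpha_0a$ with $a>0$, then at most $\alpha_0^2m$ signs of $y$ differ from those of $e_v$. Decoding the signs therefore gives an absolute $\alpha_0\in(0,1)$ and a polynomial-time map $\mathrm{Dec}$ with
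$$\|y-ae_v\|\le\alpha_0a\ \Longrightarrow\ \mathrm{Dec}(y)=v. \tag{4}$$
In particular $\|a'e_u-ae_v\|>\alpha_0a$ whenever $u\ne v$, $a>0$ and $a'\ge0$.

## 3 A Smooth Minimum Gate

**Theorem 3.1 (Minimum gate).** *There is an absolute constant $C_1$ such that the following holds for every sufficiently small fixed rational $\zeta>0$. From an instance of Square-KKT one can construct in polynomial time a number $M_0$ and explicit functions $\Theta:\mathbb R\times\mathbb R^{d_1}\to\mathbb R$ and $P:\mathbb R^{d_1}\to\mathbb R_+$ such that:*

*(i) $\|\nabla\Theta\|\le C_1$ and $\|\nabla P\|\le C_1$.*

*(ii) The difference $\Theta(s,z)-\min\{s,0\}$ has absolute value at most $M_0$. It does not depend on $s$ for $s\ge M_0$, nor for $s\le-M_0$.*

*(iii) If $\|z\|\ge M_0$, then $\nabla_z\Theta=0$, and $\nabla P(z)$ is a positive multiple of $z$ of norm at least 1.*

*(iv) Suppose $\lambda\in[\frac12,2]$ and $\|\lambda\nabla_z\Theta(s,z)+\nabla P(z)\|\le\zeta$. Then either $\partial_s\Theta(s,z)$ is within $C_1\zeta$ of $\{0,1\}$, or a solution of the instance can be computed from $z$ in polynomial time.* ∎

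Our substitute for $\min\{a,b\}$ will be $b+\Theta(a-b,z)$. The proof of Theorem 3.1 rests on four propositions. The constants $c,C$ do not depend on $\zeta$.

### 3.1 A Height Function on a Folded Sheet

**Proposition 3.1.** *One can construct $N=2^{\bar n}\ge4$ and an explicit $h:\mathbb R^2\to\mathbb R$ with the following properties. The gradient $\nabla h$ is $\zeta$-Lipschitz, and $\nabla h(x)^Tx\le0$ whenever $\|x\|\ge N$. Any rational $x$ with $\|\nabla h(x)\|\le2$ yields a solution of the instance in polynomial time.*

**Proof:** Let $\hat g(y):=\min_{p\in[0,1]^2}\{g(p)+L_1\|p-y\|^2\}$. The inner problem is $L_1$-strongly convex and $3L_1$-smooth. Its solution $p(y)$ is therefore 2-Lipschitz and can be approximated by projected gradient steps. Moreover,
$$\nabla\hat g(y)=2L_1(y-p(y))\in\nabla g(p(y))+\mathcal N_{[0,1]^2}(p(y)).$$
Thus $\nabla\hat g$ is $6L_1$-Lipschitz, and $\nabla\hat g(y)^Ty\ge0$ for $\|y\|\ge\sqrt2$.

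Take a power of two $\Lambda\ge\max\{2,120L_1/(\varepsilon_1\zeta)\}$. Put $N:=2\Lambda$ and $h(x):=-(20\Lambda/\varepsilon_1)\hat g(x/\Lambda)$. The two claims about $\nabla h$ follow. If $\|\nabla h(x)\|\le2$, then $p(x/\Lambda)$ has residual at most $\varepsilon_1/10$. By (3), one projected gradient step from a close rational approximation of that point is a solution. ∎

We next fold the exponentially large domain of $h$ into a unit sphere. Assign distinct codewords to the integers $|k|\le5N$. Let $E_k\in(\mathbb R^m)^5$ hold the codeword of $k$ in block $k\bmod5$, and zeros elsewhere. Define
$$\gamma(t):=\sum_k\kappa(t-k)E_k,\qquad \kappa(t):=\kappa_0\cos^4(\pi t/5)\,\mathbf 1_{|t|\le5/2}.$$
Each block receives at most one nonzero term. The sum $\sum_k\kappa(t-k)^2$ is constant, because $\cos^8$ has only the harmonics $0,2,4,6,8$. Choose $\kappa_0$ so that $\|\gamma\|=1$.

For $\|x\|\le4N$ and $\tau\in[0,1]$, set
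$$\Gamma(x):=\tfrac1{\sqrt2}(\gamma(x_1),\gamma(x_2)),\qquad \Gamma_\tau(x):=\big(\cos\tfrac{\pi\tau}2\,\Gamma(x),\ \sin\tfrac{\pi\tau}2\,\Gamma(x/2)\big).$$
These maps are $C^3$, with derivatives bounded by $C$. The sheet $\Gamma_\tau$ lies in the unit sphere of $\mathbb R^{d_1}$, where $d_1:=20m$. We claim that
$$\|\Gamma_\tau(x)-\Gamma_\tau(x')\|\ge c\min\{1,\|x-x'\|\}. \tag{5}$$

It suffices to prove this for $\gamma$. Suppose $|t-t'|\ge3$, and let $k$ be the integer nearest $t$. The block of $k$ in $\gamma(t')$ is a nonnegative multiple of a different codeword, so (4) applies. Suppose instead that $|t-t'|<3$. The five block norms of $\gamma(t)$ have first discrete Fourier coefficient $\frac54\kappa_0e^{2\pi it/5}$. They therefore differ from those of $\gamma(t')$ by at least $c|t-t'|$.

For a small absolute $\varrho_0$, let the *tube* consist of the unit vectors $\theta$ at distance less than $\varrho_0$ from some $\Gamma_\tau(x)$ with $\|x\|<3N$. By (5), all parameters whose images lie within $\varrho_0$ of such a $\theta$ belong to one disc of radius $C\varrho_0$. On that disc $\|\theta-\Gamma_\tau(\cdot)\|^2$ is $c$-strongly convex. Hence it has a unique minimizer $\xi(\theta)$. By the implicit function theorem, $\xi$ is $C^2$ in $(\tau,\theta)$, with derivatives bounded by $C$.

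For $a\in[0,N]$ and a smaller absolute constant $\varrho$, define
$$\nu:=\theta-\Gamma_\tau(\xi),\qquad \omega(x):=4^{-\tau}(\|x\|-a)_+^2,\qquad D:=\|\nu\|^2+\omega(\xi),\qquad \beta_{\tau,a}:=\chi(D/\varrho^2).$$
The support of $\beta_{\tau,a}$ is a compact subset of the tube, and we extend it by zero. Gradients of functions of $\theta$ are taken on the sphere.

**Proposition 3.2.** *The function $\beta=\beta_{\tau,a}(\theta)$ is explicit in $(\tau,a,\theta)$, and its first derivatives are bounded by $C$. At each $\theta$ in the tube there is a linear map $J$ with $\|J\|\le C$ and $\nabla(\psi\circ\xi)=J\nabla\psi$ for all differentiable $\psi$. If $t\ge0$ and $v^T\nabla\omega(\xi)\ge0$, then*
$$\|-t\nabla\beta+Jv\|\ge c\big(t\min\{\beta,1-\beta\}+\|v\|\big). \tag{6}$$

**Proof:** To compute $\xi$, decode all twenty blocks of $\theta$. By (4), this gives constantly many candidates, one of which is within distance $C$ of $\xi$. A grid search of constant size, followed by gradient descent, gives $\xi$ to any precision. The derivative bounds follow from those for $\xi$, since $|\omega|$ and $\|\nabla\omega\|$ are bounded on the support of $\beta$.

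Let $\Gamma'$ be the Jacobian of $\Gamma_\tau$ at $\xi$. Differentiating $(\Gamma')^T\nu=0$ gives $J=\Gamma'K^{-1}$, where $K=(\Gamma')^T\Gamma'+O(\|\nu\|)$. Hence $c\|v\|\le\|Jv\|\le C\|v\|$. The range of $J$ is orthogonal to both $\nu$ and $\theta$. It is therefore orthogonal to $\nabla\|\nu\|^2=2(\nu-(\nu^T\theta)\theta)$, a vector of norm at least $\|\nu\|$.

Now $-\nabla\beta=\mu(\nabla\|\nu\|^2+J\nabla\omega)$, where $\mu:=-\chi'(D/\varrho^2)/\varrho^2\ge0$. Also $\|\nabla\omega\|^2\ge\omega$. The square of the left side of (6) is thus at least $c(t^2\mu^2D+\|v\|^2)$. If $0<\beta<1$, then $D\ge\varrho^2$ and $\mu\ge\min\{\beta,1-\beta\}/\varrho^2$. This gives (6). ∎

From now on $\beta:=\beta_{0,N}$, and we write $z=r\theta$ with $r=\|z\|$. The homogeneous function $r(1-2\beta(\theta))$ is singular at the origin. Because the sheet can be unfolded in polynomially many steps, this singularity can be removed without creating a stationary point.

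**Proposition 3.3.** *There are $R_1=2^{\mathrm{poly}}\ge1$ and an explicit $\Phi:\mathbb R^{d_1}\to\mathbb R$ such that $|\Phi|\le r$ and $c\le\|\nabla\Phi\|\le C$ everywhere, and $\Phi=r(1-2\beta)$ for $r\ge R_1$.*

**Proof:** We join $1-2\beta$ to a linear function through functions $\psi$ on the sphere that satisfy
$$|\psi|\le1,\qquad |\psi|+\|\nabla\psi\|\ge c. \tag{7}$$
By (6) with $v=0$, every $1-2\beta_{\tau,a}$ satisfies (7). Furthermore, $\beta_{1,a}$ equals $\beta_{0,a/2}$ with the two halves of $\mathbb R^{d_1}$ interchanged. Running $\tau$ from 0 to 1 a total of $\bar n$ times therefore reduces $a$ from $N$ to 1. One further stage reduces $a$ to 0.

Now $D=\|\Psi\|^2$ for the $C^2$ map $\Psi:=(\nu,\xi)$. This map vanishes at $\theta_0:=\Gamma_0(0)$ and has a Lipschitz inverse. Let $\vartheta$ be arc length along a great circle from $\theta_0$. Then $\Psi=\vartheta\Psi'+O(\vartheta^2)$ with $\|\Psi'\|\ge c$. The support of $\beta_{0,0}$ lies in $\{\vartheta\le C\varrho\}$, and there $dD/d\vartheta\ge c\vartheta$ if $\varrho$ is small enough.

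Hence $\psi_*:=1-2\beta_{0,0}$ is nondecreasing in $\vartheta$, with derivative at least $c$ wherever $|\psi_*|\le\frac12$. It equals $-1$ near $\vartheta=0$ and $1$ near $\vartheta=\pi$.

The last stage is $(1-t)\psi_*-t\cos\vartheta$ for $t\in[0,1]$. For $t\le\frac18$, (7) follows from the properties of $\psi_*$. For $t\ge\frac18$, the derivative in $\vartheta$ is at least $\frac18\sin\vartheta$, and the absolute value is at least $\frac12$ near both poles. So (7) holds again.

Traverse each stage with zero speed at its endpoints, and reverse the whole path. We obtain $\psi_t$ for $t\in\mathbb R$, with $|\partial_t\psi_t|\le C$. It is linear for $t\le0$ and equals $1-2\beta$ for $t\ge\bar n+2$. Put $\Phi:=r\,\psi_{\delta\ln r}(\theta)$ for a small absolute constant $\delta$. The radial and angular parts of $\nabla\Phi$ are $\psi+\delta\partial_t\psi$ and $\nabla\psi$, so (7) gives the result. ∎

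### 3.2 The Gate

Let $\sigma$ be the odd function with $\sigma'(u)=\min\{1,(\frac32-|u|)_+\}$. Thus $\sigma(u)=u$ for $|u|\le\frac12$, and $\sigma=\pm1$ for $\pm u\ge\frac32$. Direct integration shows that
$$|\sigma(u)-tu\sigma'(u)|\ge\tfrac12(1-\sigma'(u))\quad\text{for }t\in[0,1]. \tag{8}$$
The expression inside the absolute value lies in $[0,1]$ for $u\ge0$, and in $[-1,0]$ for $u\le0$.

Let $\nabla^+h$ be the vector of forward differences of $h$ with step 1. It is explicit and $2\zeta$-Lipschitz, and it lies within $\zeta$ of $\nabla h$. Evaluating $h$ at $\xi(\theta)$, define
$$w:=\sqrt{1+r^2+\|\nabla^+h\|^2},\qquad u:=\frac{s-h}{w},\qquad \Theta_0(s,z):=r\big[1-\beta(\theta)(1-\sigma(u))\big].$$
Where $\beta=0$, this means $\Theta_0=r$.

**Proposition 3.4.** *For $z\ne0$ we have $\|\nabla\Theta_0\|\le C$ and $0\le\partial_s\Theta_0\le\min\{1,r\}$. If $\|\nabla_z\Theta_0\|\le8\zeta$, then $\beta>0$, and either $\|\nabla h(\xi)\|\le1$ or $\partial_s\Theta_0\ge1-C\zeta$.*

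**Proof:** We have
$$\partial_s\Theta_0=\beta\sigma'\frac rw,\qquad \partial_r\Theta_0=1-\beta+\beta\Big(\sigma-u\sigma'\frac{r^2}{w^2}\Big). \tag{9}$$
The angular part of $\nabla_z\Theta_0$ is
$$-(1-\sigma)\nabla\beta-\beta\sigma'\,J\nabla h/w+O(\zeta),$$
where the last term comes from differentiating $w$. The stated bounds follow, since $\|\nabla h\|\le2w$.

Suppose $\|\nabla_z\Theta_0\|\le8\zeta$. Then $\beta>0$, since otherwise $\partial_r\Theta_0=1$. Proposition 3.1 gives $-\nabla h^T\nabla\omega\ge0$. Therefore (6) yields
$$(1-\sigma)\min\{\beta,1-\beta\}+\beta\sigma'\|\nabla h\|/w\le C\zeta. \tag{10}$$

We first show that $\beta\ge1-C\zeta$. If $u\ge0$, both $1-\beta$ and the last term of $\partial_r\Theta_0$ are nonnegative, and the claim follows from (9). If $u<0$, then (10) gives $\min\{\beta,1-\beta\}\le C\zeta$. The value $\beta$ cannot be small, because $\partial_r\Theta_0\ge1-2\beta$.

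Now (8) and (9) give $\sigma'\ge1-C\zeta$, and then (10) gives $\|\nabla h\|\le C\zeta w$. If $\|\nabla h\|>1$, it follows that
$$1+\|\nabla^+h\|^2\le5\|\nabla h\|^2\le C\zeta^2w^2.$$
Thus $r/w\ge1-C\zeta$, and (9) gives $\partial_s\Theta_0\ge1-C\zeta$. ∎

It remains to adjust $\Theta_0$ for small $r$, for large $r$, and for very negative $s$.

**Proof of Theorem 3.1:** Let $\bar h\ge1$ bound $|h|+\|\nabla^+h\|$ on $\|x\|\le4N$. Set $T:=5\bar h+3R_1/\zeta$, $R:=8T/\zeta$ and $M_0:=20R$. Define
$$\Theta_1:=(1-\chi(r/\zeta))\,\Theta_0,\qquad \Phi_1:=(1-\chi(r/\zeta))\,r(1-2\beta),$$
$$\Theta_2:=\chi(r/(2R))\,\big[\Theta_1+(1-\chi(-s/T))(\Phi-\Phi_1)\big].$$
Let $\bar s(s)$ satisfy $\bar s(0)=0$ and $\bar s'(s)=\chi(-s/T-1)$. Then $\bar s=s$ for $s\ge-2T$, while $\bar s\in[-3T,-2T]$ for smaller $s$. It is constant for $s\le-3T$. Put
$$\Theta(s,z):=s-\bar s+\Theta_2(\bar s,z).$$
The gradient of $\Theta$ is bounded by an absolute constant $C'$. Let $P$ be the radial function with $P(0)=0$ and radial derivative $P'=(2C'+1)(1-\chi(r/R))$.

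Both functions are explicit, and (i) and (iii) are immediate. For (ii), note that $|\Theta_2|\le12R$. Also, when $s\ge M_0$ we have $\sigma(u)=1$ throughout $r\le4R$.

Assume the hypothesis of (iv). Then $r<2R$, since otherwise $\nabla P$ dominates. We claim that $\|\nabla_z\Theta\|\le8\zeta$. This is clear for $r\le R$, where $\nabla P=0$. For $R\le r<2R$, the bound $\bar s\ge-3T$ gives $u\ge-\frac12$. Then (9) gives $\partial_r\Theta\ge-\zeta$. Hence $0\le P'\le3\zeta$, and the claim follows.

There are three cases.

*Case 1: $r<R_1$ and $\bar s\le-T$.* Here $\sigma(u)=-1$, so $\Theta_1=\Phi_1$. If $\bar s\le-2T$, then $\Theta_2=\Phi$, which contradicts $\|\nabla\Phi\|\ge c$. Thus $\bar s=s$, and $|\partial_s\Theta|\le3R_1/T\le\zeta$.

*Case 2: $r\le2\zeta$ and $\bar s>-T$.* Here $0\le\partial_s\Theta\le r\le2\zeta$.

*Case 3: all remaining points.* Here $\nabla\Theta_2=\nabla\Theta_0$ at $(\bar s,z)$, so Proposition 3.4 applies. If $\|\nabla h(\xi)\|\le1$, an approximation of $\xi$ yields a solution by Proposition 3.1. Otherwise $\partial_s\Theta=1-\bar s'(1-\partial_s\Theta_0)$ is within $C\zeta$ of 1. ∎

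## 4 A Minimum of Steep Pieces that Encodes Iter

A *piece* is a function $\phi$ on an open subset of $\mathbb R^{2m}$, called its *zone*. Given finitely many pieces, let $F(x)$ be the least value of those defined at $x$. Given $M\ge1$, call $\phi$ *active* at $x$ if it is defined there and $\phi(x)<F(x)+M$.

**Theorem 4.1 (Hard minimum of pieces).** *From an instance of Iter and a rational $M\ge1$, one can define a finite family of pieces, each with one of $q=13$ colors, and compute a number $W_0$ in polynomial time, such that:*

*(i) Each gradient $\nabla\phi$ is bounded by an absolute constant $C_2$ and is $C_2$-Lipschitz.*

*(ii) At every point the active pieces have distinct colors. Let $a_i(x)$ be the value of the active piece of color $i$, or $F(x)+M$ if there is none. Then $F$ and all $a_i$ are continuous.*

*(iii) Given $x$, one can list in polynomial time a set of pieces containing all those defined at $x$, and approximate their values and gradients.*

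*(iv) If $\phi$ is active at $x$ and $\|\nabla\phi(x)\|<1/\sqrt2$, then a solution of the instance can be computed from $x$ in polynomial time.*

*(v) $F\ge-W_0$, and the only piece defined for $\|x\|\ge W_0$ is $\langle x\rangle$.* ∎

Fix $\alpha\le\min\{\alpha_0/3,1/100\}$ with $1/\alpha$ an integer. Put $A:=24/\alpha^3$ and $\ell_k:=(A+M)\alpha^{-k}$. For $i\in\{0,1\}$, let $e^i_v$ be the codeword $e_v$ placed in half $i$ of $\mathbb R^{2m}$. We may assume $n\ge1$.

**Nodes.** A node is a tuple $X=(j,t,u,i,b,V)$. Its entries are a level $j$, a time $t$, a live vertex $u\ge t$, a half $i$, a base point $b$, and a value $V$. Informally, $X$ advances from $u$ to a live vertex that is at least $t+2^j$, and writes it in half $i$.

The root is $(n,0,0,0,0,0)$. For $j\ge1$, abbreviate $(\ell,\ell',\ell''):=(\ell_{2j-2},\ell_{2j-1},\ell_{2j})$. The node then has

- one left child $(j-1,\ t,\ u,\ 1-i,\ b,\ V)$, and
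- for every live $v\ge t+2^{j-1}$, a right child $(j-1,\ t+2^{j-1},\ v,\ i,\ b+\ell'e_v^{1-i},\ V-2\ell')$.

The *ball* of $X$ is $B(b,2\ell_{2j})$. It contains the balls of the children of $X$.

**Pieces.** The *root piece* is $\langle x\rangle$, defined everywhere. Every other piece belongs to a node and has the form
$$\phi(x)=V_\phi+\langle x-c_\phi\rangle+A\,\mathrm{Hub}(\mathrm{Dist}(x,K_\phi)).$$
Here $K_\phi$ is a convex set containing the *center* $c_\phi$. The function $\mathrm{Hub}(t)$ equals $t^2/2$ for $t\le1$ and $t-\frac12$ for $t\ge1$. The zone is $\{x:\mathrm{Dist}(x,K_\phi)<w_\phi\}$.

A node of level $j\ge1$ has the following pieces, all with $w_\phi=\alpha\ell$.

- For each right child, with vertex $v$ and base $b_v$, it has a *host piece* with label $v$:
$$c_\phi=b_v,\qquad V_\phi=V-2\ell',\qquad K_\phi=\bigcup_{a\in[\ell,\ell']}B(b+ae_v^{1-i},2\alpha a).$$
- For each such $v$ and each live $v'\ge t+2^j$, it has an *exit piece* with label $v'$:
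$$c_\phi=b_v+\ell''e^i_{v'},\qquad V_\phi=V-2\ell'',\qquad K_\phi=\bigcup_{a\in[\ell,\ell'']}B(b_v+ae^i_{v'},2\alpha\ell).$$

A node of level 0 has a piece only if $S(u)$ is live. This is an exit piece with label $S(u)$. Its data are $c_\phi=b+\ell_0e^i_{S(u)}$, $V_\phi=V-2\ell_0$, $K_\phi=[b,c_\phi]$ and $w_\phi=\alpha\ell_0$.

The zone of each piece lies in the ball of its node. Every exit piece of level $j$ with label $v'$ satisfies
$$v'\text{ is live},\qquad v'\ge t+2^j,\qquad \|c_\phi-b-\ell_{2j}e^i_{v'}\|\le\alpha\ell_{2j},\qquad V_\phi=V-2\ell_{2j}. \tag{11}$$
The root node has no exit pieces, because no vertex is at least $2^n$.

**Hosts and colors.** The *host* of the root node is the root piece. A left child inherits the host of its parent. The host of a right child is the host piece created for it, whose set $K_\phi$ contains the child's ball. By induction,
$$\text{the host of }X\text{ equals }V+\langle x-b\rangle\text{ on the ball of }X. \tag{12}$$

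Let $\mathrm{rt}(X)$ count the right steps from the root to $X$. Color a piece of $X$ by its type (host or exit), by $j\bmod2$, and by $\mathrm{rt}(X)\bmod3$. The root piece receives a thirteenth color.

We establish three propositions and then prove the theorem.

**Proposition 4.1.** *A piece $\phi$ is not active at any point with $\mathrm{Dist}(x,K_\phi)\ge w_\phi/2$.*

**Proof:** Let $\phi$ belong to a node of level $j$. Then $w_\phi\ge\max\{2,\alpha^3\ell_{2j}\}$. At such a point of its zone,
$$\phi(x)\ge V-2\ell_{2j}+Aw_\phi/4\ge V+4\ell_{2j}.$$
By (12), the host is at most $V+3\ell_{2j}$ there. Finally, $\ell_{2j}\ge M$. ∎

**Proposition 4.2.** *The nodes whose balls contain $x$ form a path from the root, computable in polynomial time. Each of them has at most one piece of each type defined at $x$. The active pieces at $x$ have distinct colors.*

**Proof:** Consider a node of level $j\ge1$. Suppose $x$ lies in the ball of its right child $v$, or in the zone of one of its pieces built from $v$. Then half $1-i$ of $x-b$ is within $3\alpha a$ of $ae_v$ for some $a>0$. So (4) recovers $v$. For an exit piece, half $i$ recovers $v'$ in the same way. The ball of the left child misses the balls of the right children. This proves the first two claims.

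Let the path be $X_n,\dots,X_j$, indexed by level. If the path is empty or $j=n$, the last claim is clear. Otherwise consider $k\ge j+2$, and put $\ell=\ell_{2k-2}$.

The point $x$ lies in the ball of a grandchild of $X_k$. It is therefore within $2\alpha\ell$ of the base of $X_{k-1}$. The zones of the exit pieces of $X_k$ stay at distance at least $(1-3\alpha)\ell$ from the bases of all children of $X_k$. The zones of its host pieces stay equally far from the base of its left child. Hence a piece of $X_k$ can be defined at $x$ only if it is the host of $X_{k-1}$.

On the ball of a right child, (12) shows that its host lies below the host of its parent by at least $2\ell'-2\ell-1\ge M$. So among the hosts of $X_n,\dots,X_{j+1}$, only that of $X_{j+1}$ can be active.

Every active piece is therefore this host, a piece of $X_{j+1}$, or a piece of $X_j$. The pieces of these two nodes are distinguished by type and level parity. The host is either the root piece or belongs to a node with $\mathrm{rt}=\mathrm{rt}(X_{j+1})-1$. Since $\mathrm{rt}(X_j)-\mathrm{rt}(X_{j+1})\in\{0,1\}$, its color is different as well. ∎

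**Proposition 4.3.** *Suppose $\phi$ is active at $x$ and $\|x-c_\phi\|\le1$. Then $\phi$ is a host piece whose label solves Iter, or $\phi$ is the root piece (with center 0) and the vertex 0 solves Iter.*

**Proof:** Suppose $\phi$ is an exit piece of a child of $X$, and use the parameters of $X$.

If the child is the left one, (11) shows that $X$ has a host piece $\phi'$ with the same label and with $x\in K_{\phi'}$. Then
$$\phi'(x)\le V-\ell'\le V-2\ell-M\le\phi(x)-M.$$
If it is a right child, then $X$ similarly has an exit piece $\phi'$ with $x\in K_{\phi'}$, and
$$\phi'(x)\le V-\ell''\le V-2\ell'-2\ell-M\le\phi(x)-M.$$
Either inequality contradicts the activity of $\phi$.

Thus $\phi$ is the host of a node with base $c_\phi$, value $V$ and vertex $u$. Here $u$ is the label of $\phi$, or 0 for the root piece. Following left children leads to a node of level 0 with the same base, value and vertex. If $S(u)$ were live, the piece of that node would have value at most $V-\ell_0+2+A/2\le V-M$ at $x$. This again contradicts activity. Hence $u$ is a solution. ∎

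**Proof of Theorem 4.1:** The function $\mathrm{Hub}(\mathrm{Dist}(\cdot,K_\phi))$ is convex and 1-Lipschitz, and its gradient is 1-Lipschitz. This gives (i).

By Proposition 4.1, no piece is active near the boundary of its zone. Thus $F$ and each $a_i$ are locally minima of finitely many continuous functions. Together with Proposition 4.2, this gives (ii). Part (iii) also follows from Proposition 4.2, since each $K_\phi$ is the convex hull of two balls and projection onto it is a one-dimensional convex problem.

The Hub term is convex and is minimized at $c_\phi$. Therefore
$$\nabla\phi(x)^T(x-c_\phi)\ge\|x-c_\phi\|^2/\langle x-c_\phi\rangle.$$
So $\|\nabla\phi(x)\|<1/\sqrt2$ forces $\|x-c_\phi\|<1$. For (iv), apply Proposition 4.3 and test the vertex 0 and the labels of the listed pieces. Finally, (v) holds with $W_0:=4\ell_{2n}$. ∎

## 5 Hardness at Constant Relative Accuracy

Fix an instance of Square-KKT. By Theorem 2.1 it reduces to an instance of Iter, so it suffices to solve either one. Apply Theorem 3.1 to the first instance, with a constant $\zeta$ chosen below. Apply Theorem 4.1 to the second, with $M:=8qM_0$.

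For $a\in\mathbb R^q$ and $z=(z_2,\dots,z_q)$, define
$$g_1:=a_1,\qquad g_i:=a_i+\Theta(g_{i-1}-a_i,z_i),\qquad \mathcal C(a,z):=g_q.$$
The hard function is
$$f(x,z):=\mathcal C\big(a_1(x),\dots,a_q(x),z\big)+\sum_{i=2}^qP(z_i).$$
The next proposition shows that $\mathcal C$ ignores inputs far above the minimum.

**Proposition 5.1.** *Suppose $\min_ia_i\le U-3qM_0$. Suppose also that for every $i$, either $a_i=a_i'$ or both $a_i,a_i'\ge U$. Then $\mathcal C(a,z)=\mathcal C(a',z)$.*

**Proof:** We show by induction that either $g_i=g_i'$, or both are at least $U-2(i-1)M_0$. Put $U':=U-2(i-2)M_0$. Each of the two arguments of gate $i$ is either common to the two computations or at least $U'$ in both.

The outputs agree if both arguments are common. By Theorem 3.1(ii), they also agree if one argument is common and at most $U'-M_0$. In every other case all arguments are at least $U'-M_0$, and both outputs are at least $U'-2M_0$. This completes the induction.

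Finally, $g_q\le\min_ia_i+(q-1)M_0<U-2(q-1)M_0$. Hence $g_q=g_q'$. ∎

**Proof of Theorem 1.1:** Fix $x_0$ and apply Proposition 5.1 with $U=F(x_0)+M/2$. Near $x_0$, we may replace each $a_i$ by the piece $\phi_i$ of color $i$ that is active at $x_0$, or by a constant if there is none. This does not change $f$. Hence $f$ is differentiable, and its gradient has Lipschitz constant $2^{\mathrm{poly}}$.

Put $p_i:=\partial_s\Theta(g_{i-1}-a_i,z_i)$ and $\Lambda_i:=\prod_{k>i}p_k$. Put $\lambda_1:=\Lambda_1$, and $\lambda_i:=\Lambda_i(1-p_i)$ for $i\ge2$. Then $\sum_i\lambda_i=1$, and
$$\nabla_xf=\sum_i\lambda_i\nabla\phi_i(x),\qquad \nabla_{z_i}f=\Lambda_i\nabla_z\Theta+\nabla P(z_i). \tag{13}$$
Proposition 5.1 shows that $\lambda_i=0$ whenever $a_i(x)>F(x)+M/2$. This inequality holds if color $i$ has no active piece. By this observation and Proposition 4.1, borderline tests of activity or of zone membership do not affect the result. So $f$ is explicit. Since $q=13$, (13) gives $\|\nabla f\|\le G$ for an absolute constant $G$ that does not depend on $\zeta$.

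Suppose that $\|\nabla f(x,z)\|\le\zeta$ and that no $z_i$ yields a solution of Square-KKT. Put $\eta:=C_1\zeta$. Let $k$ be the largest index $i\ge2$ with $|p_i-1|>\eta$, and let $k=1$ if there is none.

For small $\zeta$ we have $\Lambda_k\in[\frac12,2]$. If $k\ge2$, Theorem 3.1(iv) applies to gate $k$ and gives $|p_k|\le\eta$. In either case,
$$\lambda_k\ge\tfrac13,\qquad |\lambda_i|\le2\eta(1+C_1)^q\quad\text{for }i\ne k.$$
Thus color $k$ has an active piece, and (13) gives
$$\|\nabla\phi_k(x)\|\le3\zeta+6q\eta(1+C_1)^qC_2.$$
Fix $\zeta$ so small that the right side is less than $1/\sqrt2$. Theorem 4.1(iv) then yields a solution of Iter. We have shown that every point with $\|\nabla f\|\le\zeta$ yields a solution.

Now restrict $f$ to the cube $[-W,W]^d$, where $W:=\max\{W_0,M_0\}$. At a boundary point, some block $y\in\{x,z_2,\dots,z_q\}$ has $\|y\|\ge W$. By Theorems 3.1(iii) and 4.1(v), $\nabla_yf$ is a positive multiple of $y$ with norm at least $1/\sqrt2$. The corresponding block of any normal vector has nonnegative inner product with $y$. So the residual at a boundary point is at least $1/\sqrt2>\zeta$.

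Therefore every point of the cube with residual at most $\zeta$ yields a solution. Rescaling the cube to $[0,1]^d$ multiplies all residuals and the gradient bound by the same factor. This proves hardness with $\varepsilon_0:=\zeta/G$. Membership is proved in the Appendix. ∎

**Proof of Corollary 1.1:** The function $f$ above is defined on all of $\mathbb R^d$ and is at least $-W_0-qM_0$. Let $L$ bound the Lipschitz constant of its gradient. Then $\tilde f(y):=(L/G^2)f(Gy/L)$ satisfies the hypotheses of (i) with $\Delta=2^{\mathrm{poly}}$. Also, $\|\nabla\tilde f(y)\|\le\varepsilon_0$ implies $\|\nabla f(Gy/L)\|\le\zeta$. This proves (i).

For (ii), use $\tilde f(\Delta y)/\Delta$ and $\delta:=\varepsilon_0/(2\Delta)$. The gradient of this function varies by at most $\varepsilon_0/2$ within distance $\delta$. So a $(\delta,\varepsilon_0/2)$-Goldstein stationary point has gradient norm at most $\varepsilon_0$. ∎

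## A Appendix: Membership in CLS

The argument is that of [6]. It suffices to find $x\in Q$ with $\|x-x^+\|\le\varepsilon G/(8L)$. A projected step from $x$, using a sufficiently accurate rational gradient, then has residual at most $\varepsilon G$, as in (3).

The map $x\mapsto x^+$ is 2-Lipschitz and can be approximated to any precision in polynomial time. Finding an approximate fixed point of such a map is in PPAD [5].

If $\|x-x^+\|>\varepsilon G/(8L)$, then $f(x^+)\le f(x)-\varepsilon^2G^2/(128L)$. On a grid with suitably small inverse-exponential spacing, this decrease survives rounding both the step and the function values. So the problem also reduces to a problem in PLS. By Theorem 2.1, it reduces to a problem in CLS. ∎
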